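\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand\rmrk[1]{\medskip\par\noindent\emph{#1. }}
\newcommand\A{\mathbb A}\newcommand\CC{\mathbb C}
\newcommand\QQ{\mathbb Q}\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}\newcommand\VV{\mathbb V}
\newcommand\KK{\mathbb K}\newcommand\LL{\mathbb L}
\newcommand\GL{\mathrm{GL}}\newcommand\SL{\mathrm{SL}}
\newcommand\SU{\mathrm{SU}}\newcommand\U{\mathrm U}
\newcommand\X{\mathcal X}\newcommand\Pol{\mathcal P}
\newcommand\Sch{\mathcal S}\newcommand\Four{\mathbf F}
\newcommand\half{\tfrac12}

\begin{document}
\title[Non-vanishing of non-abelian Fourier terms]{Non-vanishing of non-abelian Fourier terms for $\U(2,1)$ and of central $L$-values for $\GL(3)$}
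\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a regular algebraic, conjugate self-dual cuspidal representation of $\GL(3)$ over an imaginary quadratic field. We prove that only finitely many conjugate symplectic twists of $\Pi$ of bounded conductor and root number $1$ vanish at the center. The conductor may also contain arbitrary powers of a split prime, provided the weight of the character dominates that of $\Pi$. This extends to $\GL(3)$ the theorems of Greenberg and Rohrlich on central values of Hecke $L$-functions, with no condition on the level and no ordinarity assumption. As a consequence, the non-abelian Fourier terms of stable cusp forms on $\U(2,1)$ in the large discrete series satisfy a local-global principle with finitely many exceptions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The scalar product of a cusp form with a Poincar\'e series is a Fourier coefficient. A completeness theorem for Poincar\'e series says that each cusp form is detected by some series. It is much harder to say which series detect a given form. For the discriminant function on $\SL_2(\ZZ)$ this is Lehmer's question, which is open.

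For $\SU(2,1)$ the unipotent subgroup is a Heisenberg group, and most terms in a Fourier expansion belong to Stone--von Neumann representations. Bruggeman and Miatello \cite{BM} attach Poincar\'e series to these non-abelian terms and prove completeness results. Each of their statements is governed by the non-vanishing of a Fourier term. For a cusp form in the large discrete series, infinitely many non-abelian terms with one given central character are allowed by the representation at infinity \cite{BM2}. One would like to know which of them are really present.

For Hecke eigenforms this is a question about $L$-functions. Let the group be defined by an imaginary quadratic field $E$, and let $\Pi$ be the base change of the form to $\GL(3)$ over $E$. The non-abelian terms are then indexed by Hecke characters $\chi$ of $E$. A term that is allowed locally is non-zero exactly if $L(\half,\Pi\otimes\chi)\ne0$. This relation goes back to Gelbart and Rogawski \cite{GR}, and is a case of the Gan--Gross--Prasad conjecture proved in \cite{BLX}.

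One expects that in such a family almost all central values with root number $1$ are non-zero. For $\GL(1)$ this is a theorem of Greenberg \cite{Gr1,Gr2} and Rohrlich \cite{Roh}. For $\GL(2)$ there are the results of Cornut and Vatsal \cite{CV} and Hsieh \cite{Hs}. For $\GL(3)$, Jiang and Zhang \cite{JZ} showed that some twist is non-zero, without control of the conductor. The method of moments is far out of reach here: with the conductor of $\chi$ fixed, there are about $X$ twists of weight up to $X$, and their analytic conductor is about $X^6$.

In this paper we prove the expected statement for cohomological cusp forms on $\GL(3)$. Only finitely many of the values $L(\half,\Pi\otimes\chi)$ with root number $1$ vanish when the conductor of $\chi$ is bounded. The same holds along the anticyclotomic tower at any split prime, if the weight of $\chi$ dominates that of $\Pi$ (Theorem~\ref{thm-main}). This answers the question on Fourier terms up to finitely many exceptions (Corollary~\ref{cor-four}). It applies to the symmetric square of any non-CM newform of weight at least two (Corollary~\ref{cor-sym}).

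The proof has two parts. In Section~\ref{sect-seed} we restrict a cusp form to $\SL_2\subset\U(2,1)$, and obtain one non-zero Fourier term with $\chi$ prescribed at all non-split primes. We have no control at the split primes. In Sections~\ref{sect-padic} and~\ref{sect-proofs} we show that no control is needed there. Non-vanishing spreads along $p$-adic families of characters, and the families belonging to different split primes $p$ connect all the characters in question. This second part works for $\GL(n)$ (Theorem~\ref{thm-spread}).

The result is not effective. We prove nothing about derivatives when the root number is $-1$, or about towers in which $\chi$ does not dominate $\Pi$. For $n>3$ we do not produce the first non-zero value. Earlier work is discussed further in \S\ref{sect-comp}.

\section{Preliminaries. The group $\U(2,1)$}

Throughout, $E$ is an imaginary quadratic field and $\eta$ is its quadratic character, viewed as an idele class character or as a Dirichlet character. A prime is \emph{non-split} if it is inert or ramified. We write $[H]=H(\QQ)\backslash H(\A)$, and $\psi$ is the character of $\QQ\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$. Automorphic representations consist of smooth functions, not necessarily $K$-finite at infinity.

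\subsection{Characters}
Let $T$ be the torus of elements of norm one in $E$. An embedding $\sigma:E\to\CC$ identifies $E\otimes\RR$ with $\CC$. A character $\xi$ of $[T]$ has \emph{weight} $k\in\ZZ$ if $\xi_\infty(t)=\sigma(t)^k$. We put $\xi_E(z)=\xi(z/\bar z)$ for $z\in\A_E^\times$.

Let $\X_n$ be the set of unitary Hecke characters $\chi$ of $E$ with $\chi|_{\A^\times}=\eta^n$. For these $\chi_\infty(z)=(z/|z|)^{2\kappa}$ with $\kappa\in\frac n2+\ZZ$. Any two elements of $\X_n$ differ by a unique $\xi_E$. Multiplication by $\xi_E$ adds the weight of $\xi$ to $\kappa$.

\subsection{Representations of $\GL(n)$}
By $\Pi$ we always denote a unitary cuspidal representation of $\GL_n(\A_E)$ that is conjugate self-dual and regular algebraic. So $\Pi^c\cong\Pi^\vee$, and the parameter of $\Pi_\infty$ is the sum of the characters $(z/|z|)^{2a_i}$, with distinct $a_1,\dots,a_n\in\frac{n-1}2+\ZZ$. All components $\Pi_v$ are tempered \cite{Ca}. The conjugate symplectic twists of $\Pi$ are the $\Pi\otimes\chi$ with $\chi\in\X_n$. Their root numbers $\varepsilon(\half,\Pi\otimes\chi)$ are $\pm1$.

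Replacing $\sigma$ by $\bar\sigma$ changes the signs of $\kappa$ and of all $a_i$.

\begin{defn}
A character $\chi\in\X_n$ is \emph{$\sigma$-dominant} if $a_i+\kappa>0$ for all $i$. It is \emph{dominant} if this holds for one of the two embeddings. Two dominant characters are \emph{related} if they are dominant for the same embedding and have the same component at every non-split prime.
\end{defn}

A \emph{descent} of $\Pi$ to a unitary group in $n$ variables is a cuspidal representation $\pi$ such that each $\pi_v$ lies in the $L$-packet with parameter $\Pi_v$. For $n=3$, every choice of members of the local packets, almost all unramified, gives a descent. This holds for the quasi-split and for the definite group \cite[Ch.~13, 14]{Rog}.

\subsection{The group and its subgroups}
Let $\mathbb H=E^2$ with the skew-hermitian form $x_1\bar y_2-x_2\bar y_1$, let $W_0$ be a skew-hermitian line, and put $G=\U(\mathbb H\oplus W_0)$. Then $G(\RR)\cong\U(2,1)$. The group $G$ contains $\SU(\mathbb H)=\SL_2$ and $M=\U(W_0)=T$. In $\U(\mathbb H)$ we have the elements
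\[ z(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad d(t)=\begin{pmatrix}t&0\\0&\bar t^{-1}\end{pmatrix}. \]
Let $N$ be the unipotent radical of the stabilizer of the line $E\times0$. It is the Heisenberg group of $W_0$, with center $Z=\{z(x)\}$. We put $J=NM$.

\subsection{Weil representations}
For $\ell\in\QQ^\times$, the Stone--von Neumann representation of $N(\A)$ with central character $\psi(\ell x)$ has an $N(\QQ)$-invariant linear form $\Theta$, unique up to a scalar. Each $\chi\in\X_1=\X_3$ determines an extension $\omega_{\ell,\chi}$ of this representation to $J(\A)$; see \cite{GR,HKS,GGP}. We have
\begin{equation}\label{weil}
\omega_{\ell,\chi\xi_E}=\omega_{\ell,\chi}\otimes\xi,\qquad
\omega_{\ell,\chi}\circ\mathrm{Ad}\,d(t)\cong\omega_{\ell t\bar t,\chi}\quad(t\in E^\times).
\end{equation}
The same notation and relations apply over each $\QQ_v$.

\section{Fourier terms and central values}

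\subsection{Fourier term operators}\label{sect-ft}
Let $\pi$ be a cuspidal representation of $G(\A)$. For $\varphi\in\pi$ we have $\varphi=\sum_{\ell\in\QQ}\varphi_\ell$, where
\[ \varphi_\ell(g)=\int_{\QQ\backslash\A}\varphi\bigl(z(x)g\bigr)\,\psi(\ell x)\,dx . \]
The terms with $\ell\neq0$ form the non-abelian part of the expansion. We split them further by
\[ \Four_{\ell,\chi}(\varphi,\Phi)=\int_{[J]}\varphi(j)\,\Theta\bigl(\omega_{\ell,\chi}(j)\Phi\bigr)\,dj\qquad(\chi\in\X_3,\ \Phi\in\omega_{\ell,\chi}). \]
The part of $L^2([J])$ with central character $\psi(\ell x)$ is the tensor product of one $\omega_{\ell,\chi}$ with $L^2([T])$. Hence $\varphi_\ell(g)\ne0$ implies $\Four_{\ell,\chi}(\pi(g)\varphi,\Phi)\ne0$ for some $\chi$ and $\Phi$.

These are the adelic counterparts of the operators $\Four_{\ell,c,d}$ in \cite{BM}. The component $\chi_\infty$ plays the role of $d$, and the finite parts of $\chi$ and $\Phi$ that of $c$.

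We say that $\pi_v$ has an \emph{$(\ell,\chi_v)$-model} if there is a non-zero $J(\QQ_v)$-invariant bilinear form on $\pi_v\times\omega_{\ell,\chi_v}$, continuous if $v=\infty$. We use the following known results.

\begin{thm}\label{thm-ggp}
Let $n=3$, $\chi\in\X_3$ and $\ell\in\QQ^\times$.
\begin{enumerate}
\item[i)] We have $\varepsilon(\half,\Pi\otimes\chi)=1$ if and only if there are a line $W_0$ and a descent $\pi$ of $\Pi$ to $G$ that has $(\ell,\chi_v)$-models at all places.
\item[ii)] Let $\pi$ be a descent to $G$. The signs of $a_1+\kappa$, $a_2+\kappa$, $a_3+\kappa$ are the same for all $\chi_\infty$ for which $\pi_\infty$ has an $(\ell,\chi_\infty)$-model. If $\pi_\infty$ is in the large (that is, generic) discrete series, these characters are dominant.
\item[iii)] The operator $\Four_{\ell,\chi}$ is non-zero on a descent $\pi$ if and only if $\pi$ has $(\ell,\chi_v)$-models at all places and $L(\half,\Pi\otimes\chi)\ne0$.
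\end{enumerate}
\end{thm}

Parts i) and ii) follow from the local Gan--Gross--Prasad conjecture, proved in \cite{GI,Xu}, and from \cite{Rog}; see \cite[\S\S17, 26]{GGP}. The three signs in ii) make up the character that labels $\pi_\infty$ in its packet. Part iii) is the global conjecture for $\U(3)\times\U(1)$, proved in \cite{BLX}.

\subsection{Theta integrals}
The same central values are detected on definite groups. Let $V$ be a positive definite hermitian space and $W$ a skew-hermitian space, both of dimension $n$. For $\chi\in\X_n$ let $\omega_\chi$ be the Weil representation of $\U(V)(\A)$ attached to $\VV=V\otimes_EW$, $\psi$ and $\chi$. Its space and its theta functional $\Theta$ do not depend on $\chi$, and
\begin{equation}\label{twist}
\omega_{\chi\xi_E}=\omega_\chi\otimes(\xi\circ\det).
\end{equation}
For an automorphic form $\varphi$ on $\U(V)$ we put
\[ I_\chi(\varphi,\Phi)=\int_{[\U(V)]}\varphi(g)\,\Theta\bigl(\omega_\chi(g)\Phi\bigr)\,dg . \]
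The next criterion comes from the Rallis inner product formula. See \cite[\S10]{Ya}, and also \cite{HKS} and \cite[\S1]{GQT}.

\begin{thm}\label{thm-rallis}
Let $\pi$ be a descent of $\Pi$ to $\U(V)$. Then $L(\half,\Pi\otimes\chi)\ne0$ if and only if there is a space $W$ for which $I_\chi$ is non-zero on $\pi\times\omega_\chi$.
\end{thm}

\section{Statements of non-vanishing results}

\subsection{General non-vanishing result}

\begin{thm}\label{thm-main}
Let $\Pi$ be a regular algebraic, conjugate self-dual cuspidal representation of $\GL_3(\A_E)$, and let $D\ge1$ be an integer. Consider the characters $\chi\in\X_3$ with
\[ \varepsilon(\half,\Pi\otimes\chi)=1\qquad\text{and}\qquad L(\half,\Pi\otimes\chi)=0 . \]
\begin{enumerate}
\item[i)] Only finitely many of them have conductor dividing $D$.
\item[ii)] Let $p$ be any prime that splits in $E$. Only finitely many of them are dominant and have conductor dividing $Dp^r$ for some $r$.
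\end{enumerate}
\end{thm}

\rmrk{Remarks}(1) In ii) the weight and the exponent $r$ vary together. The prime $p$ may be $2$ or $3$, and $\Pi$ may be ramified at $p$.

(2) The root number depends only on the components of $\chi$ at the non-split primes and on the signs of the $a_i+\kappa$. For given non-split components it takes opposite values on the $\sigma$-dominant and the $\bar\sigma$-dominant characters. So the theorem always applies to one of these two families.

(3) By ii), a $p$-adic $L$-function that interpolates these values up to non-zero factors is non-zero on every anticyclotomic branch with root number $1$. For $p$-adic $L$-functions of this kind see \cite{EHLS,ACR}.

\begin{cor}\label{cor-four}
Let $\Pi$, $D$ and $p$ be as in Theorem~\ref{thm-main}. Let $\pi$ be a descent of $\Pi$ to $G$ with $\pi_\infty$ in the large discrete series. For all but finitely many $\chi\in\X_3$ of conductor dividing some $Dp^r$, and for all $\ell\in\QQ^\times$, the following are equivalent:
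\begin{enumerate}
\item[a)] $\Four_{\ell,\chi}$ is non-zero on $\pi$;
\item[b)] $\pi_v$ has an $(\ell,\chi_v)$-model for every place $v$.
\end{enumerate}
\end{cor}

In the setting of \cite[Theorem 6.1, Proposition 6.3]{BM}, the non-vanishing of a Fourier term is equivalent to the detection of the form by the truncated Poincar\'e series of that order.

\begin{cor}\label{cor-sym}
Theorem~\ref{thm-main} holds for the base change to $E$ of the adjoint lift of any non-CM holomorphic newform of weight at least $2$.

In particular, let $C/\QQ$ be an elliptic curve without complex multiplication, and let $\Psi$ be the Hecke character of an elliptic curve over $\QQ$ with complex multiplication by $E$. Then
\[ L\bigl(\mathrm{Sym}^2C_{/E}\otimes\Psi^{2j-1},\,j+1\bigr)\neq0 \]
for all but finitely many $j\ge1$ for which the root number is $1$.
\end{cor}

\subsection{The two steps of the proof}
The first step holds for all cusp forms on $G$, including Maass forms and non-generic forms.

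\begin{thm}\label{thm-seed}
Let $\pi$ be a cuspidal representation of $G(\A)$ and let $\chi_0\in\X_3$. Suppose that $\pi_v$ has a $(1,\chi_{0,v})$-model for $v=\infty$ and for every non-split prime $v$. Then $\Four_{1,\chi}$ is non-zero on $\pi$ for some $\chi\in\X_3$ that agrees with $\chi_0$ at every non-split prime.
\end{thm}

The second step holds in every rank.

\begin{thm}\label{thm-spread}
Let $n\ge1$, and suppose that $\Pi$ has a descent to a definite unitary group $\U(V)$. Suppose that $L(\half,\Pi\otimes\chi_1)\ne0$ for one dominant $\chi_1\in\X_n$. Let $D\ge1$ and let $p$ be a split prime. Then $L(\half,\Pi\otimes\chi)\ne0$ for all but finitely many $\chi$ that are related to $\chi_1$ and have conductor dividing some $Dp^r$.
\end{thm}

\rmrk{Remark}The conductor of $\chi_1$ need not divide any $Dp^r$. By the endoscopic classification \cite{KMSW}, the descent exists whenever $n\not\equiv2\bmod4$.

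\subsection{Comparison}\label{sect-comp}
For twists by Dirichlet characters, Luo \cite{Lu} for $\GL(3)$ and Radziwi{\l}{\l} and Yang \cite{RY} for $\GL(4)$ obtain infinitely many non-zero central values by averaging over the modulus. Theorem~\ref{thm-seed} refines the case $n=3$ of \cite{JZ} by prescribing $\chi$ at infinitely many places. The use of local projectors together with approximation in its proof follows Howe \cite{Ho}.

The idea of moving non-vanishing between weights and $p$-power conductors by means of a $p$-adic measure is Greenberg's \cite{Gr1,Gr2}. In higher rank, $p$-adic $L$-functions are used for non-vanishing by Eischen \cite{Ei} and by Dimitrov, Januszewski and Raghuram \cite{DJR}. Such arguments need a value known to be non-zero on each branch, usually a non-central critical value. An anticyclotomic family contains central values only. Lemma~\ref{lem-gen} is what allows a single value, of unknown conductor, to serve for all branches at all split primes.

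Measures attached to theta functions with complex multiplication are due to Finis \cite{Fi} and to Bannai and Kobayashi \cite{BK}. In the Appendix we derive the version that we need from the theory of Katz.

\section{Existence of a non-zero Fourier term}\label{sect-seed}

In this section we prove Theorem~\ref{thm-seed}. The main point is to find a non-zero term $\varphi_\ell$ in which $\ell$ is a unit at all good inert primes.

\subsection{Fourier coefficients for $\SL_2$}
Let $Q$ be a positive multiple of the discriminant of $E$. For a function $f$ on $\Gamma_1(Q)\backslash\SL_2(\RR)$ put $f_m(h)=\int_0^1f(z(x)h)e^{-2\pi imx}dx$. Let $\mathcal R$ be the set of positive integers all of whose prime factors are split and do not divide $Q$.

\begin{lem}\label{lem-sl2}
Let $f\in L^2(\Gamma_1(Q)\backslash\SL_2(\RR))$. Let $b\ne0$ be an integer whose prime factors divide $Q$, and let $m_0\ge1$ be prime to $Q$ with $\eta(m_0)=1$. If $f_{bm_0}\neq0$, then $f_{bm}\ne0$ for some $m\in\mathcal R$.
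\end{lem}

\begin{proof}
The functions whose terms of order $bm$ vanish for all $m\in\mathcal R$ form a closed subspace of $L^2$, invariant under right translation. Suppose that $f$ lies in it. Then so do the weight components of $f$ and their spectral projections for the Casimir operator. We may assume that $f$ has a single weight $k$.

Let $P$ be a Poincar\'e series of weight $k$ and non-zero order, formed with a smooth compactly supported function of the height. The spectral measure of the pair $(f,P)$ has atoms $(f^\lambda,P)$ and a density $(f^t,P)$, $t>0$. Here $f^\lambda$ is a cusp form with eigenvalue $\lambda$, and $f^t$ is a combination of Eisenstein series with parameter $\frac12+it$. The constant functions do not contribute. This measure is zero if $P$ has order $bm$ with $m\in\mathcal R$. It is non-zero for a suitable $P$ of order $bm_0$. Countably many $P$ suffice to test the vanishing of Fourier terms. So there is an automorphic form $g$, equal to some $f^\lambda$ or $f^t$, with $g_{bm_0}\ne0$ and $g_{bm}=0$ for all $m\in\mathcal R$.

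The form $g$ is a finite sum of eigenforms of the Hecke and diamond operators prime to $Q$; for Eisenstein series see \cite{Yo}. Hence its normalized Fourier coefficients satisfy
\begin{equation}\label{hecke}
c(bm)=\sum_\tau\beta_\tau\,\lambda_\tau(m)\qquad(m\ge1,\ (m,Q)=1),
\end{equation}
where $\tau$ runs over finitely many automorphic representations of $\GL_2(\A)$, with Hecke eigenvalues $\lambda_\tau$. Either all $\tau$ are unitary and cuspidal, or all have the form $\nu_1|\cdot|^{it}\boxplus\nu_2|\cdot|^{-it}$, with Dirichlet characters satisfying $\nu_1\nu_2(-1)=(-1)^k$.

Suppose that two of them, $\tau$ and $\tau'$, agree at almost all split primes. Their base changes $\tau_E$ and $\tau_E'$ then agree at almost all primes of degree one. Consider the Rankin--Selberg $L$-functions of $\tau_E\times\tau_E^\vee$, $\tau_E\times\tau_E'^\vee$ and $\tau'_E\times\tau_E'^\vee$. By the bound $7/64$ of \cite[Appendix 2]{Ki}, the inert primes contribute Euler products that converge absolutely near $s=1$. So the three poles at $s=1$ have the same order, and $\tau_E\cong\tau'_E$ by \cite{JS}. It follows that $\tau'$ is $\tau$ or $\tau\otimes\eta$. In the Eisenstein case this uses $t\ne0$, and the fact that $\eta$ is odd: the parity condition forbids twisting only one of $\nu_1,\nu_2$.

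If $\eta(m)=1$, then $\lambda_\tau(m)=\lambda_{\tau\otimes\eta}(m)$. For such $m$ we can therefore collect terms in \eqref{hecke}, and assume that any two of the $\tau$ differ at infinitely many split primes.

The functions $\lambda_\tau$ are then linearly independent on $\mathcal R$. To see this, take a shortest non-trivial relation $\sum\gamma_\tau\lambda_\tau(m)=0$ that holds for all $m\in\mathcal R$ prime to some integer $Q'$. It has at least two terms, since $\lambda_\tau(1)=1$. Let $\tau_1$ and $\tau_2$ occur, and choose a prime power $q^e\in\mathcal R$ prime to $Q'$ with $\lambda_{\tau_1}(q^e)\ne\lambda_{\tau_2}(q^e)$. Then
\[ \sum\gamma_\tau\bigl(\lambda_\tau(q^e)-\lambda_{\tau_1}(q^e)\bigr)\lambda_\tau(m)=0 \]
for all $m\in\mathcal R$ prime to $qQ'$, which is a shorter non-trivial relation.

Since $c(bm)=0$ on $\mathcal R$, all collected coefficients vanish. As $\eta(m_0)=1$, we get $c(bm_0)=0$, a contradiction.
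\end{proof}

\subsection{Choice of local vectors}
Let $S$ be a finite set of non-split primes that contains the ramified ones, and let $\mathcal I$ be the set of the remaining non-split primes. We take $S$ so large that $G$, $\pi$ and $\omega_{1,\chi_0}$ are unramified at the primes in $\mathcal I$. We now choose a non-zero pure tensor $\varphi=\otimes\varphi^{(v)}\in\pi$. At the split primes the choice does not matter.

\rmrk{Primes $q\in\mathcal I$}We take the spherical vector. It is fixed by $\SL_2(\ZZ_q)$, $N(\ZZ_q)$ and $M(\QQ_q)$. Let $\ell\in\ZZ_q^\times$ and $\chi_q=\chi_{0,q}\xi_E$. The $N(\ZZ_q)$-fixed vectors in $\omega_{\ell,\chi_q}$ form a line, on which $M(\QQ_q)$ acts by $\xi$. Hence:
\begin{equation}\label{unram}
\text{if $\ell\in\ZZ_q^\times$, an $(\ell,\chi_q)$-model vanishes on $\varphi^{(q)}$ unless $\chi_q=\chi_{0,q}$.}
\end{equation}

\rmrk{Primes $q\in S$}Consider the largest quotient of $\pi_q$ on which $z(x)$ acts by $\psi(-x)$. The group $M(\QQ_q)$ is compact. So, by the Stone--von Neumann theorem, this quotient is a direct sum of modules $\omega_{1,\chi_q}^\vee$. By assumption $\chi_{0,q}$ occurs. Choose $w\in\pi_q$ whose image is non-zero and lies in that isotypic part.

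The vector $w$ is fixed by $d(t)$ for $t$ in a compact open subgroup of $E_q^\times$. The norms of these $t$ form a compact open subgroup $\mathcal U_q$ of $\QQ_q^\times$. By \eqref{weil}, for $\ell\in\mathcal U_q$ an $(\ell,\chi_q)$-model vanishes on $w$ unless $\chi_q=\chi_{0,q}$.

For a Schwartz function $u$ put $\hat u(\ell)=\int u(x)\psi(-\ell x)dx$. Let $\hat u$ be the characteristic function of $\mathcal U_q$, and put
\begin{equation}\label{smear}
\varphi^{(q)}=\int_{\QQ_q}u(x)\,\pi_q(z(x))w\,dx .
\end{equation}
If a linear form $\mathcal L$ transforms under $z(x)$ by $\psi(-\ell x)$, then $\mathcal L(\varphi^{(q)})=\hat u(\ell)\mathcal L(w)$. Hence $\varphi^{(q)}\neq0$, and:
\begin{equation}\label{ram}
\text{for any $\ell$, an $(\ell,\chi_q)$-model vanishes on $\varphi^{(q)}$ unless $\chi_q=\chi_{0,q}$.}
\end{equation}

\rmrk{The real place}Take a vector $w$ on which the given $(1,\chi_{0,\infty})$-model does not vanish. Define $\varphi^{(\infty)}$ as in \eqref{smear}, with $\hat u\in C_c^\infty(0,\infty)$ and $\hat u(1)=1$. This is a non-zero smooth vector.

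\subsection{Proof of Theorem~\ref{thm-seed}}
Let $G^{\rm sp}$ be the restricted product of the $G(\QQ_p)$ over the split primes. The subgroup $G(\QQ)G^{\rm sp}$ is dense in $G(\A)$. Indeed, its closure contains the adelic special unitary group by strong approximation, and $M(\A)$ by weak approximation. So $\varphi(g)\ne0$ for some $g\in G^{\rm sp}$, and $\varphi_{\ell_0}(g)\ne0$ for some $\ell_0\in\QQ$.

By the choice of the functions $\hat u$, we have $\ell_0>0$ and $\ell_0\in\mathcal U_q$ for $q\in S$. Thus $\ell_0$ is a local norm at all places outside $\mathcal I$, and the product formula gives
\begin{equation}\label{recip}
\prod_{q\in\mathcal I}\eta_q(\ell_0)=1 .
\end{equation}

The function $h\mapsto\varphi(hg)$ on $\SL_2(\RR)$ is bounded. It is left invariant under a principal congruence subgroup $\Gamma(Q_0)$, where $Q_0$ is a multiple of the discriminant and has no prime factor in $\mathcal I$. After left translation by $\mathrm{diag}(Q_0^{1/2},Q_0^{-1/2})$ it is invariant under $\Gamma_1(Q_0^2)$, and $\varphi_\ell$ becomes the term of order $-Q_0\ell$. By \eqref{recip} we can apply Lemma~\ref{lem-sl2}. We obtain $h\in\SL_2(\RR)$ and $\ell>0$ such that $\varphi_\ell(hg)\ne0$ and $\ell$ is a unit at all $q\in\mathcal I$.

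By \S\ref{sect-ft} we have $\Four_{\ell,\chi}(\pi(hg)\varphi,\Phi)\ne0$ for some $\chi$ and some pure tensor $\Phi$. The element $hg$ has trivial components at the non-split primes. So \eqref{unram} and \eqref{ram} give $\chi_q=\chi_{0,q}$ for all non-split $q$.

For the same reason $\ell\in\mathcal U_q$ for $q\in S$. Hence $\ell$ is a local norm everywhere, and so $\ell=t\bar t$ with $t\in E^\times$. Conjugation by $d(t)\in G(\QQ)$ and \eqref{weil} show that $\Four_{1,\chi}$ is non-zero on $\pi$.\qed

\section{$p$-adic families of theta integrals}\label{sect-padic}

In this section $\pi$ is a descent of $\Pi$ to a definite group $\U(V)$. We fix an embedding $\sigma$, a split prime $p$, and a field isomorphism $\iota:\CC\to\overline\QQ_p$. The embedding $\iota\sigma:E\to\QQ_p$ gives an isomorphism $T(\QQ_p)\cong\QQ_p^\times$. For $t\in T(\A)$ we denote by $t_\iota\in\QQ_p^\times$ the image of its component at $p$.

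\subsection{Families of characters}\label{sect-fam}
A character $\xi$ of $[T]$ of weight $k$ has the $p$-adic avatar
\begin{equation}\label{avatar}
\xi^\iota(t)=\iota\bigl(\xi(t)\bigr)\,t_\iota^k\qquad(t\in T(\A_f)).
\end{equation}
This is a continuous character of $T(\A_f)/T(\QQ)$. Conversely, \eqref{avatar} shows that every continuous character of this group that equals $t_\iota^k$ near $1$ is the avatar of a unique $\xi$.

Let $K^p$ be the maximal compact subgroup of $T(\A_f^p)$. The map from $\ZZ_p^\times$ to $T(\A_f)/T(\QQ)K^p$ has finite kernel and cokernel. So the quotient $\Gamma_p$ of the latter group by its torsion subgroup is isomorphic to $\ZZ_p$.

\begin{defn}
We denote by $Y$ the group of characters of $[T]$ that are trivial on $T(\QQ_q)$ for all non-split primes $q$. We denote by $Y_\iota$ the group of characters $\xi$ for which $\xi^\iota$ factors through $\Gamma_p$.
\end{defn}

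For non-split $q$ we have $T(\QQ_q)\subset K^p$, so $Y_\iota\subset Y$. The group $Y_\iota$ contains characters of every weight, since $t\mapsto t^k$ extends from the open subgroup $1+p^2\ZZ_p$ to $\Gamma_p$. Its elements of weight $0$ correspond to the characters of finite order of $\Gamma_p$.

The aim of this section is the following result.

\begin{prop}\label{prop-family}
Let $\chi$ be $\sigma$-dominant, with $L(\half,\Pi\otimes\chi)\ne0$. Then $L(\half,\Pi\otimes\chi\xi_E)\ne0$ for all but finitely many $\xi\in Y_\iota$ for which $\chi\xi_E$ is $\sigma$-dominant.
\end{prop}

\subsection{Models of the Weil representation}\label{sect-models}
Let $\VV$ be an orthogonal sum of $m$ copies of one skew-hermitian line $\LL$. This decomposition gives coordinates $x_1,\dots,x_m$ over $E$.

At the real place we use the Fock model. For one of the two embeddings of $E$, which we assume to be $\sigma$, this is the space $\Pol=\CC[x_1,\dots,x_m]$ of polynomials on $\VV\otimes_{E,\sigma}\CC$. At $p$ we use the Schr\"odinger model for the polarization by the two eigenspaces of $E$. This is the space $\Sch_p$ of Schwartz functions on $\VV\otimes_{E,\iota\sigma}\QQ_p=\QQ_p^m$. In both models an element $g$ of the unitary group acts by the substitution $x\mapsto g^{-1}x$, times a scalar. Let $\Sch^p$ be the Weil representation over $\A_f^p$.

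\begin{prop}\label{prop-meas}
Let $\Phi_1,\dots,\Phi_s\in\Sch^p$, and let $\Lambda\subset\QQ_p^m$ be compact and open. There are a finite extension $\KK$ of the completed maximal unramified extension of $\QQ_p$, an element $\Omega\in\KK^\times$, and bounded $\KK$-valued measures $\mu_j$ on $\Lambda$, such that
\[ \iota\,\Theta(P\otimes\phi\otimes\Phi_j)=\Omega^{\deg P}\int_\Lambda(\iota P)(x)\;\iota\bigl(\phi(x)\bigr)\,d\mu_j(x) \]
for all homogeneous $P\in\Pol$ and all $\phi\in\Sch_p$ supported in $\Lambda$. Here $\iota$ acts on the coefficients of $P$.
\end{prop}

The proof is in the Appendix. We also need a local fact.

\begin{lem}\label{lem-supp}
Let $\tau$ be an irreducible tempered representation of $\GL_n(\QQ_p)$. Let $B$ be a non-zero bilinear form on $\Sch(M_n(\QQ_p))\times\tau$ with
\[ B\bigl(\phi(g^{-1}\,\cdot\,),\tau(g)w\bigr)=|\det g|^{n/2}B(\phi,w). \]
Then $B$ does not vanish on $\Sch(\GL_n(\QQ_p))\times\tau$.
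\end{lem}

\begin{proof}
Otherwise there is a non-zero form with this property on the set of matrices of some rank $r<n$. The orbits in this set are the fibers of $x\mapsto\ker x$. By the localization principle \cite[\S1.4]{Be}, there is such a form on a single orbit.

The orbit is isomorphic to the open set of matrices of rank $r$ in $M_{n\times r}(\QQ_p)$, where $g$ multiplies the additive Haar measure by $|\det g|^r$. Frobenius reciprocity gives a linear form $\mathcal L\ne0$ on $\tau$ with
\[ \mathcal L\bigl(\tau(h)w\bigr)=|\det h|^{n/2-r}\mathcal L(w)\qquad\text{for }h=\begin{pmatrix}1_r&*\\0&h_2\end{pmatrix}. \]
For $r=0$ this is impossible, since the central character is unitary. For $r>0$, the normalized Jacquet module of type $(r,n-r)$ has a quotient on which $h_2$ acts by $|\det h_2|^{(n-r)/2}$. So the element $\mathrm{diag}(1_r,p^{-1}1_{n-r})$, which contracts the unipotent radical, has the eigenvalue $p^{(n-r)^2/2}>1$. This contradicts Casselman's criterion for temperedness.
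\end{proof}

\subsection{Proof of Proposition~\ref{prop-family}}
By Theorem~\ref{thm-rallis} there is a space $W$ with $I_\chi\ne0$. We keep this $W$ fixed. Bases of $V$ and $W$ identify $\VV$ with $M_n(E)$. Let $\Delta$ be the determinant. It is a polynomial on $\VV$ defined over $E$, and $\Delta(gx)=\det(g)\Delta(x)$ for $g\in\U(V)$.

\rmrk{The real place}The representation $\pi_\infty^\vee$ occurs in the Weil representation. By \cite{KV}, the signature of $W$ is then given by the numbers of positive and of negative $a_i+\kappa$. So $W$ is definite. Moreover, the Fock space consists of the polynomials on $\VV\otimes_{E,\sigma}\CC$ for our embedding $\sigma$. For $\chi'\in\X_n$, the $\pi_\infty^\vee$-isotypic subspace $\Pol(\chi')$ for $\omega_{\chi'}$ is non-zero exactly if $\chi'$ is $\sigma$-dominant.

In that case $\Pol(\chi')$ is one summand in the decomposition of $\CC[M_n]$ under $\GL_n\times\GL_n$. So it is finite-dimensional and homogeneous, and
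\begin{equation}\label{cauchy}
\Pol(\chi'\xi_E)=\Delta^k\,\Pol(\chi')\qquad\text{if $\xi$ has weight $k\ge0$.}
\end{equation}

A definite space is determined by its dimension, its sign and its discriminant. The dimension of $\VV$ is odd if $n$ is odd, and its discriminant is trivial if $n$ is even. In both cases $\VV$ is an orthogonal sum of $n^2$ copies of one line. So \S\ref{sect-models} applies.

\rmrk{A family of vectors}Choose $\xi_0\in Y_\iota$ of weight $\ge0$ such that $\chi'=\chi\,\xi_{0,E}^{-1}$ is $\sigma$-dominant with the smallest possible $\kappa$. We have to consider the characters $\chi'\xi_E$ with $\xi\in Y_\iota$ of weight $k\ge0$.

For such $\xi$ define an operator on $\Pol\otimes\Sch(\GL_n(\QQ_p))\otimes\Sch^p$ by
\[ m_\xi(P\otimes\phi\otimes\Phi^p)=(\Delta^kP)\otimes\bigl((\xi_p\circ\Delta)\,\phi\bigr)\otimes\Phi^p , \]
where $\xi_p$ is viewed as a character of $\QQ_p^\times$. Let $g^p$ be the component of $g\in\U(V)(\A)$ away from $p$ and $\infty$. From \eqref{twist} and the transformation rule of $\Delta$ we get
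\begin{equation}\label{commute}
\omega_{\chi'\xi_E}(g)\,m_\xi=\xi(\det g^p)\;m_\xi\,\omega_{\chi'}(g).
\end{equation}

There are pure tensors $\varphi$ and $\Phi'$ with $I_\chi(\varphi,\Phi')\neq0$, where the real component of $\Phi'$ lies in $\Pol(\chi)$. We apply Lemma~\ref{lem-supp} to a twist of $\pi_p$ by a unitary character, and may then assume that the $p$-component of $\Phi'$ is supported in $\GL_n(\QQ_p)$. By \eqref{cauchy} we can write $\Phi'=m_{\xi_0}\Phi$, where $\Phi$ is a pure tensor with real component in $\Pol(\chi')$. Put
\[ I(\xi)=I_{\chi'\xi_E}(\varphi,m_\xi\Phi). \]
Then $I(\xi_0)\ne0$.

\rmrk{Interpolation}Let $K\subset\U(V)(\A_f)$ be a compact open subgroup that fixes $\varphi$ and $\Phi$. Let $g_1,\dots,g_s\in\U(V)(\A_f)$ represent the double cosets $\U(V)(\QQ)\backslash\U(V)(\A_f)/K$. All $\xi\in Y_\iota$ are trivial on $K^p$. So \eqref{commute} gives
\[ I(\xi)=\sum_{j=1}^s\xi(\det g_j^p)\;\Theta\bigl(m_\xi(P_j\otimes\phi_j\otimes\Phi_j)\bigr), \]
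where, with volume factors $c_j$,
\[ P_j\otimes\phi_j\otimes\Phi_j=c_j\int_{\U(V)(\RR)}\varphi(g_jg)\,\omega_{\chi'}(g_jg)\Phi\,dg . \]
These vectors do not depend on $\xi$. The $P_j$ lie in $\Pol(\chi')$ and have a common degree $e$. The $\phi_j$ have compact support in $\GL_n(\QQ_p)$. Proposition~\ref{prop-meas} and \eqref{avatar} give
\[ \iota I(\xi)=\Omega^{e+nk}\sum_{j=1}^s\int\xi^\iota\bigl(\det g_j^p,\Delta(x)\bigr)\,(\iota P_j)(x)\,\iota\bigl(\phi_j(x)\bigr)\,d\mu_j(x). \]
Here $(\det g_j^p,\Delta(x))$ lies in $T(\A_f^p)\times\QQ_p^\times=T(\A_f)$. We push the measures forward to $\Gamma_p$, and enlarge $\KK$ if necessary. This yields a bounded $\KK$-valued measure $\nu$ on $\Gamma_p\cong\ZZ_p$ with
\[ \iota I(\xi)=\Omega^{e+nk}\int_{\Gamma_p}\xi^\iota\,d\nu . \]

Since $I(\xi_0)\ne0$, the measure $\nu$ is non-zero. It corresponds to a non-zero power series with bounded coefficients in the discretely valued field $\KK$. By the Weierstrass preparation theorem, $\nu$ annihilates only finitely many continuous characters of $\Gamma_p$. So $I(\xi)\ne0$ for all but finitely many $\xi$. For these $\xi$, Theorem~\ref{thm-rallis} gives $L(\half,\Pi\otimes\chi'\xi_E)\ne0$.\qed

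\section{Proofs of non-vanishing results}\label{sect-proofs}

\subsection{Linking the families}
We now let $p$ and $\iota$ vary.

\begin{lem}\label{lem-gen}
The group $Y$ is generated by the subgroups $Y_\iota$, where $p$ runs over the split primes and $\iota$ over the isomorphisms $\CC\to\overline\QQ_p$.
\end{lem}

\begin{proof}
Let $T^{\rm ns}$ be the product of the compact groups $T(\QQ_q)$ over the non-split primes. Suppose that $x=x_\infty x_f\in T(\A)$ is annihilated by all $Y_\iota$. By Pontryagin duality it suffices to show that $x\in T(\QQ)T^{\rm ns}$.

Fix $p$ and $\iota$. The characters of weight $0$ in $Y_\iota$ separate the points of $\Gamma_p$. So $x_f$ has trivial image in $\Gamma_p$. Take $\lambda\in Y_\iota$ of weight $1$. Then $\lambda^\iota(x_f)=1$, and $\lambda(x)=1$ gives $\lambda(x_f)=\sigma(x_\infty)^{-1}$. By \eqref{avatar},
\begin{equation}\label{link}
\iota\bigl(\sigma(x_\infty)\bigr)=x_\iota .
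\end{equation}

The right-hand side depends only on the restriction of $\iota$ to $\sigma(E)$. Hence the complex number $\sigma(x_\infty)$ is fixed by all automorphisms of $\CC$ over $\sigma(E)$. So it equals $\sigma(t)$ with $t\in T(\QQ)$. Now \eqref{link} says that $x$ and $t$ have the same component at every split prime. Thus $x\in tT^{\rm ns}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-spread}}
Choose $\sigma$ such that $\chi_1$ is $\sigma$-dominant. Let $Y^+$ be the set of $\xi\in Y$ for which $\chi_1\xi_E$ is $\sigma$-dominant. It consists of the elements whose weight is at least a certain bound, and it parametrizes the characters related to $\chi_1$. Put
\[ \mathcal N=\bigl\{\xi\in Y^+\;:\;L(\half,\Pi\otimes\chi_1\xi_E)\ne0\bigr\}. \]
We have $1\in\mathcal N$. Proposition~\ref{prop-family} says, for every split prime and every $\iota$:
\begin{equation}\label{coset}
\text{if a coset of $Y_\iota$ meets $\mathcal N$, then it meets $Y^+\smallsetminus\mathcal N$ in a finite set.}
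\end{equation}

Fix $\iota_0:\CC\to\overline\QQ_p$ for the given prime $p$. We claim that every coset $\xi Y_{\iota_0}$ in $Y$ meets $\mathcal N$.

By Lemma~\ref{lem-gen} we can write $\xi=y_1\cdots y_s$ with $y_i\in Y_{\iota_i}$. Choose $\lambda_i\in Y_{\iota_i}$ of weight $1$, for $0\le i\le s$. The quotients $\lambda_i/\lambda_0$ have weight $0$, and hence finite order. So the $\lambda_i$ have a common power $u$ of positive weight, which lies in every $Y_{\iota_i}$.

Call $\zeta\in Y$ \emph{good} if $\zeta u^j\in\mathcal N$ for all large $j$. By \eqref{coset} the trivial character is good. If $\zeta$ is good, then $\zeta Y_{\iota_i}$ meets $\mathcal N$, and \eqref{coset} shows that $\zeta y_i$ is good. By induction $\xi$ is good. Since $u\in Y_{\iota_0}$, the claim follows.

Finally, if the conductor of $\chi_1\xi_E$ divides some $Dp^r$, then $\xi\in Y$ is trivial on an open subgroup $K'\subset K^p$ that depends only on $D$ and $\chi_1$. The group $T(\A_f)/T(\QQ)K'$ has a finite torsion subgroup, with quotient $\Gamma_p$. The restriction of $\xi^{\iota_0}$ to this torsion subgroup determines the coset $\xi Y_{\iota_0}$. So only finitely many cosets occur, and \eqref{coset} applies to each of them.\qed

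\subsection{Proofs of Theorem~\ref{thm-main} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Only finitely many characters of conductor dividing $D$ are not dominant. So i) follows from ii).

The dominant characters of conductor dividing some $Dp^r$ fall into finitely many classes of related characters. Consider a class that contains a character $\chi_0$ with root number $1$. Theorem~\ref{thm-ggp}~i) gives a descent $\pi$ to $G$ with $(1,\chi_{0,v})$-models at all places. By Theorem~\ref{thm-seed}, $\Four_{1,\chi_1}$ is non-zero on $\pi$ for some $\chi_1$ that agrees with $\chi_0$ at all non-split primes.

By Theorem~\ref{thm-ggp}~iii) we have $L(\half,\Pi\otimes\chi_1)\neq0$. The representation $\pi_\infty$ has a model for both $\chi_{0,\infty}$ and $\chi_{1,\infty}$. So $\chi_1$ is related to $\chi_0$, by Theorem~\ref{thm-ggp}~ii). Since $\Pi$ also has a descent to a definite group, Theorem~\ref{thm-spread} shows that only finitely many central values in the class vanish.
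\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-four}]
Clearly a) implies b). If b) holds, then $\chi$ is dominant and has root number $1$, by parts i) and ii) of Theorem~\ref{thm-ggp}. Outside the finite set in Theorem~\ref{thm-main}~ii), which does not depend on $\ell$, part iii) gives a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-sym}]
The adjoint lift of a non-CM newform of weight $k$ is cuspidal and self-dual \cite{GJ}. Its base change to $E$ remains cuspidal, because $3$ is odd. It is conjugate self-dual, with $(a_1,a_2,a_3)=(k-1,0,1-k)$. The unitary normalizations of the $\Psi^{2j-1}$ are distinct elements of $\X_3$ of bounded conductor, and $j+1$ is the central point.
\end{proof}

\appendix
\section{Theta functions and $p$-adic measures}

We prove Proposition~\ref{prop-meas}. The models and the functional $\Theta$ are tensor products over the $m$ lines, and each $\Phi_j$ is a finite sum of pure tensors. Taking product measures, we reduce to $m=1$.

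\subsection{Coordinates}
A suitable basis of $\LL$ over $\QQ$ identifies its symplectic group with $\SL_2$, and the Weil representation with $\Sch(\A)$. Then $z(b)$ acts by $\psi(bx^2)$, and $\Theta(\Phi)=\sum_{x\in\QQ}\Phi(x)$.

For $\zeta$ in the upper half-plane, with imaginary part $y$, put
\[ h_{k,\zeta}(x)=e^{2\pi i\zeta x^2}\cdot\exp\Bigl(-\frac{\partial_x^2}{16\pi y}\Bigr)x^k . \]
These are Hermite functions. The metaplectic group acts on them by
\[ g\,h_{k,\zeta}=j(g,\zeta)^{-k-1/2}\,h_{k,g\zeta}, \]
where $j$ is the usual automorphy factor. The group $T(\RR)$ is the stabilizer of a point $\zeta_0$, and $x^k\in\Pol$ corresponds to $h_{k,\zeta_0}$. In particular $\sigma(t)=j(t,\zeta_0)$ for $t\in T(\QQ)$.

Take $g_p\in\SL_2(\QQ_p)$ with $g_ptg_p^{-1}=\mathrm{diag}(t_\iota^{-1},t_\iota)$ for $t\in T(\QQ_p)$, and fix a metaplectic lift of it. Then $\phi\mapsto g_p^{-1}\phi$ identifies the model $\Sch_p$ with the $p$-component of $\Sch(\A)$.

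Multiplying $g_p$ on the left by a diagonal matrix dilates the variable, which only rescales $\Omega$ and the measures. So we may assume that $\Lambda=\ZZ_p$. A change of basis by $\gamma\in\SL_2(\QQ)$ replaces $g_p$ by $g_p\gamma^{-1}$. So we may assume that $g_p\equiv1\bmod p^2$. After a further diagonal change of basis, close to $1$ at $p$, all $\Phi_j$ are supported in $\prod_{q\ne p}\ZZ_q$.

\subsection{The theorem of Katz}
The elliptic curve $A=\CC/(\ZZ\zeta_0+\ZZ)$ has complex multiplication by an order that is maximal at $p$. So it has potentially good ordinary reduction at the place given by $\iota$.

We identify its $p$-adic Tate module with the row vectors, by $(c,d)\mapsto c\zeta_0+d$. Multiplication by $\sigma(t)$ becomes right multiplication by $t$. The bottom row of $g_p$ is an eigenvector with eigenvalue $\iota\sigma(t)$, and $t$ acts on the tangent space by the same scalar. So this row generates the Tate module of the formal group, and makes $A$ a trivialized elliptic curve in the sense of Katz.

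Let $Q\ge5$ be prime to $p$. Let $F$ be a nearly holomorphic modular form of integral weight $w$ on some $\Gamma_1(Qp^r)$. Its value at the trivialized curve is
\[ F[A]=(F|_w\gamma)(\zeta_0),\qquad\gamma\in\SL_2(\ZZ),\quad\gamma\equiv1\bmod Q,\quad\gamma\equiv g_p\bmod p^r . \]
Let $\widehat F$ be the Fourier expansion of the constant term of $F$ as a polynomial in $1/y$.

We use the comparison of complex and $p$-adic values at CM points, together with the $q$-expansion principle for $p$-adic modular functions. See \cite[Ch.~V, VIII]{Ka1} and \cite[\S\S2.4, 2.6]{Ka2}. They give a field $\KK$ as in the proposition and an $\Omega\in\KK^\times$ with two properties. First, $\Omega^{-w}\iota F[A]$ lies in $\KK$ if $\iota\widehat F$ has coefficients in $\KK$. Second, for any finite set of forms $F_w$ of weights $w$,
\begin{equation}\label{katz}
\Bigl|\sum_w\Omega^{-w}\,\iota F_w[A]\Bigr|_p\le\Bigl\|\sum_w\iota\widehat F_w\Bigr\|_p ,
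\end{equation}
where $\|\cdot\|_p$ is the supremum of the absolute values of the coefficients.

\subsection{The measures}
Let $\vartheta(\zeta)=\sum_{x\in\ZZ}e^{2\pi i\zeta x^2}$. For $\phi$ locally constant on $\ZZ_p$ put
\[ F_{k,\phi}(\zeta)=\vartheta(\zeta)\sum_{x\in\ZZ}\phi(x)\,\Phi_j(x)\,h_{k,\zeta}(x). \]
This is a nearly holomorphic form of weight $k+1$ on some $\Gamma_1(Qp^r)$, where $Q$ depends only on $\Phi_1,\dots,\Phi_s$. We have
\[ \widehat F_{k,\phi}=\vartheta(\zeta)\sum_{x\in\ZZ}x^k\phi(x)\,\Phi_j(x)\,e^{2\pi i\zeta x^2}. \]
The invariance of $\Theta$ under $\gamma$ gives
\[ F_{k,\phi}[A]=c\;\Theta(x^k\otimes\phi\otimes\Phi_j). \]
Here $c$ is $\vartheta(\zeta_0)$ times a root of unity, and does not depend on $k$ or $\phi$. It is non-zero, since $\vartheta$ has no zeros in the upper half-plane.

A locally polynomial function on $\ZZ_p$ can be written uniquely as $f=\sum_kx^k\,\iota\phi_k$, with locally constant $\phi_k$. Put
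\[ \mu_j(f)=\sum_k\Omega^{-k}\,\iota\Theta(x^k\otimes\phi_k\otimes\Phi_j). \]
The series $\sum_k\iota\widehat F_{k,\phi_k}$ is $\vartheta$ times $\sum_xf(x)\,\iota\Phi_j(x)\,e^{2\pi i\zeta x^2}$. So \eqref{katz} gives $|\mu_j(f)|_p\le C\sup|f|_p$, with $C$ independent of $f$. Hence $\mu_j$ extends to a bounded measure on $\ZZ_p$. It takes values in $\KK$ once we adjoin $\iota c$ and the values of the $\iota\Phi_j$. This proves Proposition~\ref{prop-meas}.\qed

\end{document}
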